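\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\di}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\yy}{\langle y\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\tU}{\tilde U}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remarks}{Remarks}[section]

\begin{document}
\title{Compactness for the equivariant Yamabe problem}
\author{Claude}
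\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, in every dimension $n$, the compact group actions for which Schoen's compactness conjecture holds among invariant metrics. It holds if and only if $n\leq 24$, or the action has only finitely many finite orbits, or $n\leq 31$ and the identity component of the group is $SO(n-1)$. In particular, the critical dimension of the axially symmetric Yamabe equation is $31$.
\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $n\geq 3$, and $G$ is a compact Lie group acting smoothly and effectively on $M$, with identity component $G_0$. For a $G$-invariant metric $g$, we write $\Delta_g=-\mathrm{div}_g\nabla$ and
$$L_g=\Delta_g+\frac{n-2}{4(n-1)}R_g .$$
If $L_g$ is not positive, the conformal class of $g$ contains only one metric of constant scalar curvature, up to scaling. We therefore assume that $M$ carries an invariant metric with $L_g>0$, or equivalently an invariant metric of positive scalar curvature. Up to scaling, the invariant metrics of constant scalar curvature conformal to $g$ then correspond to the elements of
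$$\cM^G(g)=\bigl\{u\in C^\infty(M):\ u>0,\ u\text{ is $G$-invariant},\ L_gu=n(n-2)u^{\frac{n+2}{n-2}}\bigr\}.$$

E.~Hebey and M.~Vaugon \cite{HV} reduced the existence of a minimizing element of $\cM^G(g)$ to a strict inequality, which they conjectured. Their conjecture follows from their own work, the work of F.~Madani \cite{Mad1,Mad2} and the positive mass theorem. For trivial $G$, R.~Schoen conjectured much more than existence, namely that the set of all solutions is compact. This paper solves the corresponding problem for an arbitrary group.

\medskip

\paragraph{\textsc{Equivariant compactness problem}}\emph{For which actions does the following property hold?}
\begin{itemize}
\item[(C)] \emph{For every smooth $G$-invariant metric $g$ with $L_g>0$ which is not conformally diffeomorphic to the round sphere, $\cM^G(g)$ is compact in $C^2(M)$.}
\end{itemize}

\medskip

Without symmetry, the answer is known.

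\begin{theorem}[M.~Khuri, F.~Marques and R.~Schoen \cite{KMS}; S.~Brendle \cite{Br2}; S.~Brendle and F.~Marques \cite{BM}]\label{known}
Let $G$ be trivial. Property \emph{(C)} holds if $n\leq 24$. It fails on $S^n$ if $n\geq25$.
\end{theorem}

The first assertion gives (C) for every $G$ when $n\leq24$. In higher dimensions, (C) is elementary if no orbit is finite. Non-compact examples for the equivariant equation are due to P.~T.~Ho \cite{Ho}; see \cite{AHP} for an account and for a CR analogue. The sharp vanishing order of the Weyl tensor at blow-up points is the subject of \cite{GLM}. Our result is the following classification.

\medskip

\paragraph{\textbf{Main theorem}}\emph{Property \emph{(C)} holds if and only if at least one of the following conditions is satisfied:
\begin{enumerate}
\item $n\leq 24$;
\item $G$ has only finitely many finite orbits;
\item $n\leq 31$ and $G_0$ is isomorphic to $SO(n-1)$.
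\end{enumerate}
If none is satisfied, every invariant metric with positive conformal Laplacian is a $C^1$ limit of smooth invariant metrics $g$, not locally conformally flat, for which $L_g>0$ and $\cM^G(g)$ is unbounded in $L^\infty$.}

\begin{corollary}\label{cor}
Property \emph{(C)} holds in every dimension for torus actions with isolated fixed points. For the standard action of $SO(k)$ on $S^n$, it holds exactly for $n\leq31$ when $k=n-1$, and exactly for $n\leq 24$ when $k\leq n-2$.
\end{corollary}

\begin{remarks}
\begin{enumerate}
\item No bound on the energy is assumed, and no hypothesis is made on the Weyl tensor.
\item As in Theorem \ref{known}, compactness relies on the positive mass theorem: a complete scalar-flat manifold which is asymptotically flat of order greater than $(n-2)/2$ has positive mass unless it is Euclidean. For arbitrary dimension we refer to \cite{SY,Loh,BW}. For the spin case, the reduction to simple asymptotics and the case of equality, see \cite{LP}. The non-compactness statement does not use this theorem.
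\end{enumerate}
\end{remarks}

The proof of compactness follows the strategy of Schoen and of \cite{KMS}, where everything depends on the sign of a quadratic form $\cP$ in the Taylor coefficients of the metric. An invariant solution can concentrate only at fixed points of $G_0$. If these are finite in number, the leading homogeneous term of the metric decides the sign. That term always has the right sign, which is the phenomenon behind the theorems of T.~Aubin \cite{Aub} and F.~Madani \cite[Theorem 3.1]{Mad1} (see also \cite{Br1}).

If the fixed points are not isolated, we must know the sign of $\cP$ on all tensors invariant under the isotropy group. The form splits into blocks, as in \cite{KMS} and, for higher order equations, in \cite{GKW}. In Section \ref{S2} we find a local formula for the only block which survives axial symmetry. In Section \ref{S3} we show that this block is positive exactly up to dimension $31$. Section \ref{S4} proves compactness. Section \ref{S5} constructs blowing-up sequences; there we keep the bubbles fixed and solve for the metric.

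\section{Computation of the Pohozaev form}\label{S2}

Until Section \ref{S6} we assume $n\geq25$. We put
$$a=\frac{n-2}{2},\qquad b=a-1,\qquad d=[a],\qquad c=\frac{n-2}{4(n-1)},\qquad p=\frac{n+2}{n-2},$$
and $f(s)=n(n-2)s_+^p$. On $\R^n$, let $\yy=(1+|y|^2)^{1/2}$ and $U=\yy^{2-n}$, so that $\Delta U=f(U)$. Let $\cL=\Delta-f'(U)$ and $X=y\cdot\nabla+a$. It is classical that the solutions of $\cL z=0$ which tend to $0$ at infinity, or belong to $D^{1,2}(\R^n)$, are the linear combinations of $Z_0=XU$ and $Z_j=\partial_jU$.

Let $\cS$ be the space of symmetric trace-free matrices $H(y)$ with polynomial entries of degree at most $d$. Let $\cS'$ be the subspace of those of degree less than $a$. The homogeneous part of degree $q$ is denoted by $H_q$. By \cite{Br2}, $L_{\exp H}=\Delta+A_1+A_2+\cdots$, where the linear and quadratic terms are the symmetric operators
\begin{gather*}
A_1u=\partial_i(H_{ij}\partial_ju)+c(\partial_i\partial_jH_{ij})u,\qquad A_2u=-\tfrac12\partial_i((H^2)_{ij}\partial_ju)+cR_2u,\\
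R_2=-\partial_i(H_{il}\partial_jH_{jl})+\tfrac12|\mathrm{div}H|^2-\tfrac14|\partial H|^2 .
\end{gather*}
The matrix $\partial_iU\partial_jU-c\,\partial_i\partial_j(U^2)$ is a multiple of the identity. Hence $\int UA_1U=0$, and the same holds for all translates and dilates of $U$. Differentiating gives $\int Z_jA_1U=0$ for $0\leq j\leq n$. By the Fredholm alternative in weighted spaces, there is a unique decaying function $v=v(H)$ such that
$$\cL v=-A_1U,\qquad \int f'(U)Z_jv=0\quad(0\leq j\leq n).$$
It satisfies $|\partial^kv|\leq C\sum_q|H_q|\yy^{\max(q,1)+2-n-k}$. We define the quadratic forms
\begin{align*}
E(H)&=-\int_{\R^n}(UA_2U+vA_1U) &&(H\in\cS'),\\
\cP_R(H)&=\int_{B_R}(XU\,A_2U+Xv\,A_1U+XU\,A_1v) &&(H\in\cS),
\end{align*}
and $\cP=\lim_{R\to\infty}\cP_R$ on $\cS'$. The associated symmetric bilinear forms are denoted by the same letters.

\begin{lemma}\label{deriv}
Let $H\in\cS'$, and let $(D,Z)$ be either $(y\cdot\nabla,XU)$ or $(\partial_\xi,\partial_\xi U)$ with $\xi\in\R^n$. Then
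$$E(H,DH)=\int Z\bigl(A_2U+A_1v-\tfrac12f''(U)v^2\bigr).$$
Moreover $\cP(H)=E(H,y\cdot\nabla H)$.
\end{lemma}

\begin{proof}
The integral $\int(UA_2U+2vA_1U+|\nabla v|^2-f'(U)v^2)$ is stationary in $v$ at $v(H)$, where it equals $-E(H)$. It is unchanged when $H,U,v$ are translated or dilated together, $U$ and $v$ having weight $a$. Differentiating this invariance gives the first formula. The integral of the last two terms is invariant by itself, so
$$\tfrac12\int XUf''(U)v^2=\int Xv\,\cL v=-\int Xv\,A_1U.$$
This gives the second formula.
\end{proof}

Let $\cN=\{H\in\cS: H(y)y=0\}$. Its elements have no term of degree $0$ or $1$. We use the variable $t=\log r$, where $r=|y|$, and write $T=\tanh t$ and $S=\sech^2t$. Functions are multiplied by $r^a$. Then $U$ becomes $\tU=(2\cosh t)^{-a}$, $v$ becomes a function $\tilde v$, and $X$ becomes $\partial_t$.

A tensor $H\in\cN$ becomes a family $k(t)=\sum e^{qt}k_q$ of trace-free symmetric tensors on $S^{n-1}$. With $\delta^2=\mathrm{div}\,\mathrm{div}$ and $L^2(S^{n-1})$ norms,
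\begin{gather}
r^2\partial_i\partial_jH_{ij}=\delta^2k,\qquad \int_{S^{n-1}}r^2R_2\,\di\sigma=-\tfrac14\bigl(\|k'\|^2+Q(k)\bigr),\label{cyl}\\
Q(k)=\|\nabla k\|^2+2\|k\|^2-2\|\mathrm{div}\,k\|^2.\notag
\end{gather}
Since $U$ is radial, $A_1U=c(\partial_i\partial_jH_{ij})U$ and $A_2U=cR_2U$. The function $\delta^2k$ contains no spherical harmonic of degree $0$ or $1$, so neither does $v$. In particular $v(0)=0$ and $\nabla v(0)=0$. Also $\partial_i(H_{ij}\partial_jv)$ has zero mean on spheres, so that
\begin{equation}\label{PR}
\cP_R(H)=c\int_{-\infty}^{\log R}\!\!\int_{S^{n-1}}\bigl(\tU\tU'\,r^2R_2+(\tU\tilde v)'\,\delta^2k\bigr)\di\sigma\,\di t .
\end{equation}

Let $Y$ run through an orthonormal basis of spherical harmonics of degrees $l\geq2$, and let $Y^\circ$ be the trace-free Hessian of $Y$. Put
$$\lambda=l(l+n-2),\qquad \tau=\frac{\lambda}{2a+1}\in(1,l^2),\qquad \mu=l+a,\qquad \kappa=2a(2a+1)\tau(\tau-1).$$
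The Ricci identities give $\nabla^*\nabla Y^\circ=(\lambda-2n+2)Y^\circ$ and $\mathrm{div}\,Y^\circ=-(\kappa/\lambda)\nabla Y$. Therefore
$$\|Y^\circ\|^2=\kappa,\qquad \delta^2Y^\circ=\kappa Y,\qquad Q(Y^\circ)=-(2a-1)\tau\kappa .$$
We decompose
$$k=k^0+\sum_Y\psi_Y(t)Y^\circ,\qquad \delta^2k^0=0 .$$
This decomposition is orthogonal for the $L^2$ product and for $Q$. As $\partial_i\partial_jH_{ij}$ is a polynomial, $\psi_Y$ is a combination of the $e^{qt}$ with $q=l+2,l+4,\dots$ and $q\leq d$. Conversely, each such $e^{qt}Y^\circ$ is a polynomial tensor, and so belongs to $\cN$. We say that $H$ is of \emph{scalar type} if $k^0=0$.

We have $Q(k^0)\geq0$. Indeed, $k^0$ is the sum of a divergence-free tensor and of the Lie derivative of the metric along a divergence-free vector field. The latter lies in the kernel of $Q$, because $-Q/4$ is the Hessian of the total scalar curvature on metrics with the round volume form.

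Finally, let
$$\sL_j=-\partial_t^2+\mu^2-j(j+1)S .$$
On multiples of $Y$, the operator $\cL$ becomes $\sL_{a+1}$.

\begin{theorem}\label{formula}
Let $H\in\cN\cap\cS'$ and $\Phi_Y=\psi_Y''-\tau\psi_Y$. Then
\begin{equation}\label{E}
E(H)=\frac c4\int_\R\tU^2\bigl(\|(k^0)'\|^2+Q(k^0)\bigr)\di t+\frac c4\sum_Y\kappa\,\langle\tU\Phi_Y,\sL_b^{-1}\tU\Phi_Y\rangle ,
\end{equation}
and $E$ is positive definite on $\cN\cap\cS'$. The relation $\sL_b^{-1}(\tU\Phi_Y)=\chi_Y\sech^bt$ defines an isomorphism $\psi_Y\mapsto\chi_Y$ onto
$$V_l=\mathrm{span}\{e^{st}: s=l+1,l+3,\dots,\ s<b\}.$$
If $H$ is of scalar type, then $\cP(H)=\frac{ac}4\sum_Y\kappa\,\fp(\chi_Y)$, where, with $w=\chi\sech^bt$,
\begin{equation}\label{p}
\begin{split}
\fp(\chi)&=\int_\R Tw\,(-w''+\mu^2w-b^2Sw)\,\di t\\
&=\int_\R T\sech^{2b}t\,\bigl(\chi'^2+(\mu^2-b^2+(2b+1)S)\chi^2\bigr)\di t .
\end{split}
\end{equation}
\end{theorem}

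\begin{proof}
All the integrands below decay exponentially. By \eqref{cyl}, and since $c\kappa=a^2\tau(\tau-1)$, the contribution of $\psi Y^\circ$ to $E$ is $c\kappa/4$ times
\begin{equation}\label{e}
\int\tU^2\bigl(\psi'^2-(2a-1)\tau\psi^2\bigr)+4a^2\tau(\tau-1)\langle\tU\psi,\sL_{a+1}^{-1}\tU\psi\rangle .
\end{equation}
Put $D_j=\partial_t+jT$. Then $\sL_j=D_j^*D_j+\mu^2-j^2$ and $\sL_{j-1}=D_jD_j^*+\mu^2-j^2$. As $\mu\geq a+2$, the operators $\sL_{a+1},\sL_a,\sL_b$ are positive, and
$$\lambda\sL_b^{-1}=1-D_a\sL_a^{-1}D_a^*,\qquad (2a+1)(\tau-1)\sL_{a+1}^{-1}=1-D_{a+1}^*\sL_a^{-1}D_{a+1}.$$
Let $\varphi=D_{a+1}(\tU\psi)=\tU(\psi'+T\psi)$. From $\tU'=-aT\tU$ and $\lambda-\tau=2a\tau$ we get
$$D_a^*(\tU\Phi)=\sL_a(\tU\psi')-2a\tau\varphi .$$
Consequently
\begin{align*}
\lambda\langle\tU\Phi,\sL_b^{-1}\tU\Phi\rangle
&=\int\tU^2\bigl(\Phi^2-\psi''^2-\lambda\psi'^2+4a\tau\psi'(\psi'+T\psi)\bigr)-4a^2\tau^2\langle\varphi,\sL_a^{-1}\varphi\rangle\\
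&=\int\tU^2\bigl(\lambda\psi'^2+\tau^2\psi^2\bigr)-4a^2\tau^2\langle\varphi,\sL_a^{-1}\varphi\rangle ,
\end{align*}
where the term $-2\tau\tU^2\psi\psi''$ has been integrated by parts. On the other hand,
$$\langle\varphi,\sL_a^{-1}\varphi\rangle=\int\tU^2\psi^2-(2a+1)(\tau-1)\langle\tU\psi,\sL_{a+1}^{-1}\tU\psi\rangle.$$
Substituting and dividing by $\lambda$, we obtain exactly \eqref{e}. This proves \eqref{E}. The map $\psi\mapsto\Phi$ is bijective because $q^2>\tau$, and positivity follows.

Next,
$$2\sL_b(e^{st}\sech^bt)=\sech^at\,\bigl((\mu^2-(b-s)^2)e^{(s+1)t}+(\mu^2-(b+s)^2)e^{(s-1)t}\bigr).$$
The first coefficient is positive, and the second vanishes for $s=l+1$. So $\chi\mapsto\Phi$ is triangular and invertible.

By Lemma \ref{deriv}, the contribution of $\psi Y^\circ$ to $\cP$ is $c\kappa/4$ times
$$\langle w,\tU\Phi'\rangle=\langle w,(\partial_t+aT)\sL_bw\rangle=ab\int TSw^2+a\int Tw\,\sL_bw=a\,\fp(\chi).$$
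The second expression in \eqref{p} follows by integration by parts.
\end{proof}

For $H\in\cN$, put $\|H\|_R^2=\sum_{q<a}|H_q|^2+|H_a|^2\log R$. The last term is absent when $n$ is odd.

\begin{lemma}\label{coer}
\begin{enumerate}
\item Let $H\in\cN$. There is $\kappa_0>0$ such that, if $R_i\to\infty$ and $0<\e_i\leq1/R_i$, then $\cP_{R_i}(H(\e_i\,\cdot))\geq\kappa_0\|H(\e_i\,\cdot)\|_{R_i}^2$ for large $i$.
\item Suppose that $\fp$ is positive definite on $V_l$ for all $l\geq 2$. There is $\kappa_0>0$ such that $\cP_R(H)\geq\kappa_0\|H\|_R^2$ for all large $R$ and all $H\in\cN$ of scalar type.
\end{enumerate}
\end{lemma}

\begin{proof}
If $q+q'<2a$, then $\cP_R(H_q,H_{q'})$ converges as $R\to\infty$. For $0\neq H_q\in\cN$ with $q<a$, we have $\cP(H_q)=qE(H_q)>0$.

Consider now $k=e^{at}(k_a^0+\sum\beta_YY^\circ)$. As $t\to\infty$, we have $e^{at}\tU\to1$, $\tilde v\to-c\sum\kappa\beta_YY/\mu^2$ and $\tilde v'\to0$. By \eqref{PR} and the identity
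$$a^2-(2a-1)\tau+4a^2\tau(\tau-1)/\mu^2=(a^2-\tau)^2/\mu^2,$$
we find
$$\lim_{R\to\infty}\frac{\cP_R(H_a)}{\log R}=\frac{ac}4\Bigl(a^2\|k^0_a\|^2+Q(k^0_a)+\sum_Y\kappa\beta_Y^2\frac{(a^2-\tau)^2}{\mu^2}\Bigr).$$
This form is positive definite, since $\tau<l^2<a^2$.

Assertion (2) follows, because the terms mixing $H_a$ with lower degrees are $o(\|H\|_R^2)$. In (1), the nonzero homogeneous part of lowest degree dominates both sides, because $\e_i\log R_i\to0$.
\end{proof}

\section{The critical dimension of the scalar type}\label{S3}

\begin{theorem}\label{sign}
If $25\leq n\leq31$, then $\fp$ is positive definite on $V_l$ for every $l\geq2$. If $n\geq32$, then $\fp$ takes a negative value on $V_2$.
\end{theorem}

\begin{proof}
Let $J_B(\chi)=\int_\R T\sech^Bt\,\chi^2\di t$. For $|\sigma|<B$, let
$$I_B(\sigma)=\int_\R e^{\sigma t}\sech^Bt\,\di t=\frac{2^{B-1}}{\Gamma(B)}\Gamma\Bigl(\frac{B+\sigma}2\Bigr)\Gamma\Bigl(\frac{B-\sigma}2\Bigr).$$
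With $\sigma=s+s'$, we have $J_B(e^{st},e^{s't})=\sigma I_B(\sigma)/B$. By \eqref{p},
\begin{gather}
\fp(\chi)=J_{n-4}(\chi')+(\mu^2-b^2)J_{n-4}(\chi)+(n-3)J_{n-2}(\chi),\label{three}\\
\fp(e^{st},e^{s't})=\frac{\sigma I_{n-4}(\sigma)}{n-4}\Bigl(ss'+\mu^2-b^2+\frac{(n-4)^2-\sigma^2}{n-2}\Bigr).\label{matrix}
\end{gather}
For $B<B'$, the quotient $I_B/I_{B'}$ is a constant times a product of two Beta integrals. Hence, for $B\leq B'$, there is a positive measure $\varpi$ such that
\begin{equation}\label{mix}
I_B(\sigma)=I_{B'}(\sigma)\int_\R e^{\sigma t_0}\di\varpi(t_0)\qquad(|\sigma|<B).
\end{equation}
Multiplying the matrix entries by $e^{\sigma t_0}$ amounts to replacing $\chi$ by $\chi(\cdot+t_0)$, and this translation preserves every span of exponentials.

\smallskip
1. \emph{The cases $n\leq28$, and $n\leq31$ with $l\geq3$.} We claim that $J_{26}$ is positive definite on the span of $e^{3t},e^{5t},\dots,e^{11t}$, and $J_{30}$ on the span of $e^{4t},e^{6t},\dots,e^{12t}$. In the variable $x=T$, these forms are
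$$\int_{-1}^1x\,\pi(x)^2(1-x)^\alpha(1+x)^\beta\di x,\qquad \deg \pi\leq4,$$
with $(\alpha,\beta)=(1,15)$ and $(2,18)$. By Gauss quadrature, it suffices to check that the zeros of the Jacobi polynomial $P_5^{(\alpha,\beta)}$ are positive. This is clear from the alternating signs in
\begin{align*}
32P_5^{(1,15)}&=65780x^5-177100x^4+172040x^3-70840x^2+10340x-28,\\
32P_5^{(2,18)}&=142506x^5-380016x^4+370188x^3-157248x^2+26026x-784 .
\end{align*}

By \eqref{mix}, positivity persists when $B$ decreases, as long as the exponents used stay below $B/2$. It also persists when all the exponents are increased by the same $\delta>0$, because $Te^{2\delta t}\geq T$. In the cases considered, $\dim V_l\leq5$. Moreover either $n-2\leq26$ and $l+1\geq3$, or $n-2\leq30$ and $l+1\geq4$. So the three terms of \eqref{three} are positive.

\smallskip
2. \emph{The cases $l=2$, $n=29,30,31$.} Here $\mu=b+3$. Let $m=\dim V_2-1$ and $\nu=b-3-2m$, so that $(m,\nu)=(4,\frac32),(4,2),(5,\frac12)$ respectively. With $z=(1+T)/2$, the functions $w=\chi\sech^bt$ are the functions $z^{\mu/2}(1-z)^{\nu/2}\pi(z)$ with $\deg\pi\leq m$.

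Let $\pi_k$ be the Jacobi polynomials for the weight $z^\mu(1-z)^\nu$ on $(0,1)$, normalized by $\pi_k(1)=1$. Put
$$N_k=2k+\mu+\nu+1,\qquad e_k=\frac{k!\,(\mu+1)_k}{(\nu+1)_k(\mu+\nu+1)_k},$$
where $(x)_k$ is the rising factorial. For the corresponding functions $w_k$, Jacobi's equation reads
$$-w_k''+\mu^2w_k=\bigl((\mu^2-\nu^2)z+\tfrac14(N_k^2-1)S\bigr)w_k .$$
Scale the weight to have mass $1/N_0$, and denote its scalar product by $(\cdot,\cdot)$. The classical formulas for Jacobi polynomials give
\begin{gather*}
(\pi_j,\pi_k)=\delta_{jk}\frac{e_k}{N_k},\qquad \Bigl(\pi_j,\frac{\pi_k}{1-z}\Bigr)=\frac{e_{\max(j,k)}}\nu,\\
(T\pi_k,\pi_k)=\frac{(\mu^2-\nu^2)e_k}{N_k(N_k^2-1)},\qquad (T\pi_k,\pi_{k+1})=\frac{2(k+1)(k+1+\mu)e_k}{N_k(N_k+1)(N_k+2)} .
\end{gather*}
We insert $\pi=\sum x_k\pi_k$ in the first line of \eqref{p}, and use $\di t=2\,\di z/S$, $S=4z(1-z)$ and $T=1-2(1-z)$. We find that $\fp$ is a positive multiple of
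$$\frac1\nu\sum_{j,k}e_{\max(j,k)}x_jx_k-\sum_k\alpha_kx_k^2-\sum_{k<m}\beta_kx_kx_{k+1},$$
where
$$\alpha_k=\frac{e_k}{N_k}\Bigl(1+\frac{4b^2}{N_k^2-1}\Bigr),\qquad \beta_k=2\,\frac{4b^2-(N_k+1)^2}{\mu^2-\nu^2}\,(T\pi_k,\pi_{k+1}).$$
In the variables $(-1)^k(x_0+\dots+x_k)$, the matrix $\mathsf M$ of this form has five diagonals:
\begin{gather*}
\mathsf M_{kk}=\frac{e_k-e_{k+1}}\nu-\alpha_k-\alpha_{k+1}+\beta_k,\\
\mathsf M_{k,k+1}=-\alpha_{k+1}+\frac{\beta_k+\beta_{k+1}}2,\qquad \mathsf M_{k,k+2}=\frac{\beta_{k+1}}2 .
\end{gather*}
In these formulas $e_{m+1}$, $\alpha_{m+1}$ and $\beta_m$ are to be read as $0$. The entries are rational numbers. The table lists them multiplied by $10^5$, with an error less than $1$, together with the rounded pivots of Gaussian elimination.
$$\begin{array}{c|l|rrrrrr}
n&&k=0&1&2&3&4&5\\\hline
29&10^5\mathsf M_{kk}&22282&5291&2027&946&4763\\
&10^5\mathsf M_{k,k+1}&-3955&-1726&-964&-595\\
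&10^5\mathsf M_{k,k+2}&215&71&0\\
&\text{pivots}&0.223&0.046&0.014&0.0032&0.036\\\hline
30&10^5\mathsf M_{kk}&17273&3577&1218&513&1892\\
&10^5\mathsf M_{k,k+1}&-2982&-1133&-563&-315\\
&10^5\mathsf M_{k,k+2}&154&44&0\\
&\text{pivots}&0.173&0.031&0.008&0.0015&0.012\\\hline
31&10^5\mathsf M_{kk}&44499&14834&7559&4585&2997&62811\\
&10^5\mathsf M_{k,k+1}&-7920&-4851&-3460&-2759&-2243\\
&10^5\mathsf M_{k,k+2}&550&358&170&0\\
&\text{pivots}&0.445&0.134&0.059&0.027&0.0035&0.48
\end{array}$$
The pivots of the three integer matrices remain positive after subtracting $5$ from each diagonal entry, which absorbs the rounding. So $\mathsf M$ is positive definite.

\smallskip
3. \emph{The case $n\geq32$.} Define $c_3,c_5,\dots,c_{13}$ by
$$\sum_sc_s\rho^{(s-3)/2}=(\rho-2)(3\rho-11)(2\rho-15)(\rho-20)(\rho-100).$$
Then $\chi=\sum c_se^{st}$ belongs to $V_2$. For $\sigma=6,8,\dots,26$, the numbers $W_\sigma=\sigma I_{28}(\sigma)/(2I_{28}(6))$ are exactly
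\begin{gather*}
3,\quad 6.8,\quad 17,\quad 48.45,\quad 161.5,\quad 646,\quad 3197.7,\\
20429.75,\quad 179781.8,\quad 2451570,\quad 69052555 .
\end{gather*}
Summing over $s$ and $s'$ gives the exact values
\begin{align*}
\Sigma_0=\sum c_sc_{s'}W_\sigma&=-4\,345\,663\,989.6,\\
\Sigma_1=\sum ss'c_sc_{s'}W_\sigma&=477\,262\,094\,569.8,\\
\Sigma_2=\sum\sigma^2c_sc_{s'}W_\sigma&=750\,714\,447\,279.6 .
\end{align*}
Apply \eqref{matrix}, and \eqref{mix} with $B=28$ and $B'=n-4$. The integral $\int\fp(\chi(\cdot+t_0))\,\di\varpi(t_0)$ is then a positive multiple of
$$\Sigma_1+\Bigl(3(n-1)+\frac{(n-4)^2}{n-2}\Bigr)\Sigma_0-\frac{\Sigma_2}{n-2}<\Sigma_1+119\,\Sigma_0<0 .$$
Thus $\fp$ is negative on some translate of $\chi$.
\end{proof}

\section{Equivariant version of the theorem of Khuri, Marques and Schoen}\label{S4}

\begin{theorem}\label{compact}
Let $n\geq25$. If condition $(2)$ or $(3)$ of the main theorem is satisfied, then \emph{(C)} holds.
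\end{theorem}

Fix $g$ as in (C). By elliptic estimates, Harnack's inequality and the positivity of $L_g$, it suffices to bound $\cM^G(g)$ from above. Suppose that $u_i\in\cM^G(g)$ and $\max u_i\to\infty$. We pass to subsequences without further notice.

For $x\in M$, let $g_x=\Lambda_x^{4/(n-2)}g$ be a conformal normal metric \cite[Section 5]{LP}. This means that $\Lambda_x(x)=1$, $\nabla\Lambda_x(x)=0$, and $\det g_x=1+O(r^n)$ in $g_x$-normal coordinates at $x$. We may take $\Lambda_x$ bounded in every $C^k$, uniformly in $x$. Write $g_x=\exp h$ in these coordinates. The Taylor polynomial of order $d$ of $h$ belongs to $\cN$. It is invariant under the isotropy group of $x$, because the relevant jet of $\Lambda_x$ is unique.

Given points $x_i$ and scales $s_i$, with $s_i=1$ or $s_i\to0$, we consider the metrics $g_i=s_i^{-2}g_{x_i}$ and the solutions $\hat u_i=s_i^au_i/\Lambda_{x_i}$ in $g_i$-normal coordinates at $x_i$. This is an \emph{isolated blow-up} if $0$ is a local maximum of $\hat u_i$, if $\e_i=\hat u_i(0)^{-1/a}\to0$, and if $\hat u_i\leq Cr^{-a}$ on a fixed ball. It is \emph{simple} if, moreover, the product of $r^a$ and the spherical mean of $\hat u_i$ has exactly one critical point in a fixed interval $(0,\rho_0)$. We put $V_i(y)=\e_i^a\hat u_i(\e_iy)$.

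We use the following facts, which hold in all dimensions. The first is Schoen's selection of concentration points (\cite[Section 5]{LZ}, \cite{KMS}). The others are in \cite[Section 4]{Mar}.
\begin{itemize}
\item[(F1)] There are finite sets $S_i$ of local maxima of $u_i$ such that $d(x,x')^au_i(x)\geq1$ for distinct $x,x'\in S_i$, and
$$u_i\leq C\max_{x\in S_i}\bigl(d(\cdot,x)+u_i(x)^{-1/a}\bigr)^{-a}.$$
\item[(F2)] At an isolated blow-up, $V_i\to U$ in $C^2_{loc}(\R^n)$.
\item[(F3)] At an isolated simple blow-up, there is $\rho_1>0$ such that $V_i\leq CU$ for $|y|\leq\rho_1/\e_i$. Moreover $\hat u_i(0)\hat u_i\to\Psi$ in $C^2_{loc}(B_{\rho_1}\setminus\{0\})$, where $\Psi$ is a positive solution of the limiting linear equation with a non-removable singularity at $0$.
\end{itemize}

Consider an isolated simple blow-up. We often drop the index $i$. In the variable $y$, the metric is $\exp h$, with $h(y)y=0$. Let $H\in\cN$ be the Taylor polynomial of $h$, so that $|H_q|\leq C\e^q$, and let $v=v(H)$. Put
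$$\omega=\sum_q|H_q|\yy^q\leq C(\e\yy)^2,\qquad \eta=\e\yy\,\omega+(\e\yy)^{d+1}.$$
Then $h-H=O(\eta)$, $\tr h=O((\e\yy)^n)$ and $v=O(\omega U)$. In these estimates each derivative gains a factor $\yy^{-1}$.

The next lemma is the only place where the symmetry is used.

\begin{lemma}\label{sym}
There is $\kappa_0>0$ such that, for every $\rho\in(0,1)$, we have $\cP_R(H)\geq\kappa_0\|H\|_R^2$ for $R=\rho/\e_i$ and $i$ large.
\end{lemma}

\begin{proof}
By (F2), $x_i$ is a nondegenerate critical point of $u_i$. The orbit $G_0x_i$ is connected and consists of critical points, so $x_i$ is fixed by $G_0$. Equivalently, its $G$-orbit is finite.

Under condition (2), we may therefore assume that $x_i$ does not depend on $i$. Then $H=H^0(s_i\e_i\,\cdot)$ for a fixed $H^0\in\cN$, and Lemma \ref{coer}(1) applies.

Under condition (3), $G_0=SO(n-1)$ acts faithfully on $T_{x_i}M$. By dimension, this representation is the sum of the standard and the trivial one. An invariant trace-free symmetric tensor on $S^{n-1}$ has the form $\phi(y_1)(\di y_1\otimes \di y_1)^\circ$, so it is the trace-free Hessian of any $F(y_1)$ with $F''=\phi$. If it also satisfies $\delta^2k=0$, it is orthogonal to itself. Thus $k^0=0$ and $H$ is of scalar type. We conclude by Theorem \ref{sign} and Lemma \ref{coer}(2).
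\end{proof}

The following estimate is a variant of those of \cite{KMS}.

\begin{lemma}\label{pointwise}
If $\rho_1$ is small enough, then $|\partial^k(V-U-v)|\leq C\eta\yy^{2-n-k}$ for $k\leq2$ and $|y|\leq\rho_1/(2\e)$.
\end{lemma}

\begin{proof}
Let $z=V-U-v$, and take $\rho_1$ so small that $|v|\leq U/2$. Then $f(V)-f(U+v)=\beta z$, where $0\leq\beta\leq C\yy^{-4}$ and $\beta\to f'(U)$ locally uniformly. Since $\cL v=-A_1U$,
\begin{align*}
(L_{\exp h}-\beta)z={}&-(L_{\exp h}-\Delta-A_1)U-(L_{\exp h}-\Delta)v\\
&+f(U+v)-f(U)-f'(U)v .
\end{align*}
The right-hand side is $O(\eta\yy^{-n})$.

The function $\eta U$ is a positive combination of powers $\yy^{-\gamma}$ with $0<\gamma<n-2$. Hence, for $\rho_1$ small and $R_0$ large,
$$(L_{\exp h}-\beta)(\eta U)\geq C^{-1}\eta\yy^{-n}\qquad\text{for }R_0\leq|y|\leq\rho_1/\e.$$
On the outer boundary, $|z|\leq CU\leq C\eta U$. The maximum principle gives
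$$|z|\leq C(1+m_i)\eta U,\qquad m_i=\max_{B_{R_0}}|z|/\eta(0).$$
Suppose that $m_i\to\infty$. Then $z/(m_i\eta(0))$ converges to a nonzero solution of $\cL z=0$ which is $O(\yy^{d+3-n})$, and whose value and gradient vanish at $0$. No nonzero combination of the $Z_j$ has this property. So $m_i$ is bounded, and Schauder estimates give the derivatives.
\end{proof}

For a function $u$ on a punctured ball, let
$$\Pi(\rho,u)=\int_{|x|=\rho}\Bigl(au\,\partial_ru+\rho(\partial_ru)^2-\frac\rho2|\nabla u|^2\Bigr).$$
If $A$ is a constant, then $\Pi(\rho,r^{2-n}+A)=-2a^2|S^{n-1}|A$.

\begin{lemma}\label{local}
At an isolated simple blow-up, $\liminf_{\rho\to0}\Pi(\rho,\Psi)\geq0$. Moreover the limit of the metrics $g_i$ is $\delta_{jk}+O(r^{d+1})$.
\end{lemma}

\begin{proof}
Let $\rho<\rho_1/2$ and $R=\rho/\e$. The constants below do not depend on $\rho$. Pohozaev's identity is
$$\Pi(R,V)+2a^2R\int_{|y|=R}V^{p+1}=\int_{B_R}XV\,(L_{\exp h}-\Delta)V .$$
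By (F3), the left-hand side is $\e^{2a}(\Pi(\rho,\Psi)+o(1))$.

On the right we insert $V=U+v+z$. Since $h(y)y=0$,
$$(L_{\exp h}-\Delta)U=c(\partial_i\partial_jh_{ij}+R_2)U+O\bigl(((\omega+\eta)\eta+(\e\yy)^n)\yy^{-n}\bigr).$$
Also $\int_{B_r}\partial_i\partial_jh_{ij}=-r^{-1}\int_{|y|=r}\tr h$. So the spherical mean of $\partial_i\partial_jh_{ij}$, which is all that matters against the radial function $UXU$, is $O(\e^n\yy^{n-2})$. By Lemma \ref{pointwise}, the right-hand side is therefore
$$\cP_R(H)+O\Bigl(\int_{B_R}\bigl((\omega+\eta)\eta+(\e\yy)^n\bigr)\yy^{2-2n}\Bigr).$$
As $d+1-a\geq\frac12$, we have
\begin{gather*}
\int_{B_R}\omega^2\yy^{2-2n}\leq C\|H\|_R^2,\qquad\int_{B_R}\eta^2\yy^{2-2n}\leq C\rho\,(\|H\|_R^2+\e^{2a}),\\
\int_{B_R}(\e\yy)^n\yy^{2-2n}\leq C\rho^2\e^{2a}.
\end{gather*}
The Cauchy--Schwarz inequality and Lemma \ref{sym} now give, for small $\rho$,
$$\Pi(\rho,\Psi)+C\rho^{1/2}\geq\frac{\kappa_0}2\limsup_{i\to\infty}\e^{-2a}\|H\|_R^2 .$$
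This proves the first assertion. It also shows that $\e^{-q}H_q\to0$ for all $q\leq d$, which is the second.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{compact}}]
1. \emph{Every isolated blow-up is simple.} Otherwise, the second critical point of $r^a$ times the spherical mean of $\hat u_i$ tends to $0$. By (F2), it is much larger than $\e_i$. Rescale so that it equals $1$. We obtain an isolated simple blow-up whose limit metric is Euclidean. By Harnack's inequality, $\Psi$ is defined, positive and harmonic on $\R^n\setminus\{0\}$. So $\Psi=\alpha(r^{2-n}+A)$ with $\alpha>0$. The critical point at $r=1$ forces $A=1$, which contradicts Lemma \ref{local}.

2. \emph{The points of $S_i$ stay apart.} Otherwise, let $s_i\to0$ be their minimal distance, attained at $x_i$ and $x_i'$. After rescaling by $s_i$ around $x_i$, the sets $S_i$ converge to a discrete set $S_\infty\subset\R^n$ with at least two points. At the points of $S_i$, the rescaled functions are bounded below by (F1).

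If they were bounded above at each of these points, they would be locally bounded by (F1). The limit would be a positive solution of $\Delta u=f(u)$ on $\R^n$ with two critical points. This is excluded by the classification of such solutions \cite{CGS}.

So one point of $S_\infty$ is an isolated blow-up, which is simple by step 1. By (F3) and Harnack's inequality, $\hat u_i\to0$ off $S_\infty$. By (F1), Harnack's inequality and the lower bound, every point of $S_\infty$ is then an isolated simple blow-up. Consequently $\Psi$ is a positive harmonic function on $\R^n\setminus S_\infty$ with a pole at each point of $S_\infty$. By B\^ocher's theorem and the maximum principle, $\Psi=\alpha(r^{2-n}+A+O(r))$ near $0$, with $\alpha,A>0$. This contradicts Lemma \ref{local} again.

3. \emph{Conclusion.} The sets $S_i$ converge to a finite set, and some $x_i\in S_i$, $x_i\to P$, is an isolated simple blow-up with $s_i=1$. By Harnack's inequality and B\^ocher's theorem, $\Psi$ is a positive multiple of $\mathcal G+\phi$. Here $\mathcal G$ is the Green function at $P$ of the conformal Laplacian of $g_\infty=\lim g_{x_i}$, and $\phi\geq0$ is smooth near $P$.

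By Lemma \ref{local}, $g_\infty=\delta_{jk}+O(r^{d+1})$. Hence $\mathcal G=r^{2-n}+w$ with $\partial^kw=O(r^{d+3-n-k})$. The scalar-flat metric $\mathcal G^{4/(n-2)}g_\infty$ is thus asymptotically flat of order $d+1>a$. Let $\bar w$ be the spherical mean of $w$.

We compute the mass in inverted coordinates. Quadratic terms do not contribute, because $d+1>a$. Neither do the terms linear in $h=\log g_\infty$, because $h(x)x=0$ and $\tr h=O(r^n)$. So the mass is a positive multiple of
$$A=\lim_{r\to0}\Bigl(\bar w+\frac{r\bar w'}{n-2}\Bigr).$$
Since $(M,g)$ is not conformally diffeomorphic to the sphere, the positive mass theorem gives $A>0$. The terms quadratic in $w+\phi$ are negligible in $\Pi$ as well, and we obtain
$$\lim_{\rho\to0}\Pi(\rho,\mathcal G+\phi)=-2a^2|S^{n-1}|(A+\phi(P))<0 .$$
This contradicts Lemma \ref{local}.
\end{proof}

\section{Construction of invariant blowing-up sequences}\label{S5}

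Let $P$ be a point with finite orbit, and let $\Gamma\subset O(n)$ be its isotropy group. Suppose that the space $\ff\subset\R^n$ of vectors fixed by $\Gamma$ contains a unit vector $e$. On the space of $\Gamma$-invariant elements of $\cS'$, define
$$\cB(H)=\bigl(E(H,y\cdot\nabla H),\ \xi\mapsto E(H,\partial_\xi H)\bigr)\in\R\times\ff^* .$$
A \emph{regular zero} of $\cB$ is a zero at which the differential of $\cB$ is onto.

\begin{theorem}\label{glue}
If $\cB$ has a regular zero, then every invariant metric with positive conformal Laplacian is a $C^1$ limit of smooth invariant metrics $g$, not locally conformally flat, for which $L_g>0$ and $\cM^G(g)$ is unbounded.
\end{theorem}

\begin{proof}
Every object defined near $P$ will be $\Gamma$-invariant, and is transported by $G$ to the other points of the orbit of $P$. Let $\zeta$ be a radial cut-off function, equal to $1$ on $B_1$ and supported in $B_2$.

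\smallskip
1. \emph{The metrics.} In normal coordinates at $P$, we use $\zeta(x/\delta)$ to interpolate between the given metric and the Euclidean one. As $\delta\to0$, the change tends to $0$ in $C^1$ and the curvature stays bounded. So the scalar curvature converges in $L^{n/2}$, and the conformal Laplacian remains positive. After scaling, the metric is Euclidean on $B_1$, where $\Gamma$ acts linearly.

Take $e=\partial/\partial x_1$. Replace $\di x_1^2$ by $(1+\phi)^2\di x_1^2$, where $\phi\neq0$ is small, radial about $-e/2$ and supported near that point. The resulting metric $g_0$ is not locally conformally flat. Indeed, its Weyl tensor vanishes only where the Hessian of $\phi$ in $(x_2,\dots,x_n)$ is pure trace, and this cannot hold everywhere.

By hypothesis, there are a closed ball $\mathbb B\subset\R\times\ff^*$, of center $0$ and radius $r_0$, and an affine family $(H^s)_{s\in\mathbb B}$ of invariant tensors, such that $|\cB(H^s)-s|\leq r_0/2$. Let $d'$ be the largest integer less than $a$, and put
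$$x_j=2^{-j}e,\qquad\rho_j=2^{-j-3},\qquad\e_j=2^{-j^2},\qquad\theta_j=\e_j^{d'+1/4}.$$
For $\mathbf s=(s_j)_{j\geq j_0}\in\prod_j\mathbb B$, let $g_{\mathbf s}$ be $g_0$ outside the disjoint balls $B(x_j,2\rho_j)$, and
$$g_{\mathbf s}=\exp\Bigl(\theta_j\,\zeta\Bigl(\frac{x-x_j}{\rho_j}\Bigr)H^{s_j}\Bigl(\frac{x-x_j}{\e_j}\Bigr)\Bigr)\qquad\text{on }B(x_j,2\rho_j).$$
The $C^k$ norm of the $j$-th exponent is at most $C_k\e_j^{1/4}\rho_j^{-k}$. Hence $g_{\mathbf s}$ is smooth and invariant, and it is $C^2$ close to $g_0$ when $j_0$ is large. The map $\mathbf s\mapsto g_{\mathbf s}$ is continuous from the product topology to $C^2$. All the estimates below are uniform in $\mathbf s$ and in large $j_0$.

\smallskip
2. \emph{Reduction.} Fix $j$. We work with the metric $\e_j^{-2}g_{\mathbf s}$, its conformal Laplacian $L$, and the coordinate $y=(x-x_j)/\e_j$. Write $\theta=\theta_j$, $R=\rho_j/\e_j$ and $H=H^{s_j}$. On $B_R$ the metric is $\exp(\theta H)$. Since $a\geq d'+\frac12$,
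$$R^{-a}=o(\theta),\qquad\theta R^{d'}=o(1).$$
Let $Z_\alpha$ denote $XU$ and the derivatives of $U$ along a basis of $\ff$. These functions span the $\Gamma$-invariant part of the kernel of $\cL$. Put $\hat U=\zeta(2y/R)U$ and $\hat Z_\alpha=\zeta(2y/R)Z_\alpha$.

On $G$-invariant $H^1$ functions we use the norm $\|w\|^2=\int wLw$. It controls the $L^{2n/(n-2)}$ norm uniformly. Let $\mathcal K$ be the orthogonal complement of the $\hat Z_\alpha$.

For large $j$, the compression of $1-L^{-1}f'(\hat U)$ to $\mathcal K$ has a uniformly bounded inverse. Otherwise, there would be unit vectors $w_j\in\mathcal K$ whose images tend to $0$. Their weak limit in the variable $y$ would be an invariant element of $\ker\cL$ orthogonal to the $Z_\alpha$, hence zero. Then $\int f'(\hat U)w_j^2\to0$, and so $\|w_j\|\to0$, which is absurd.

Since $d'<a$, the function $\yy^{d'-n}$ belongs to $L^{2n/(n+2)}$. Therefore
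$$\|L\hat U-f(\hat U)\|_{2n/(n+2)}\leq C(\theta+R^{-a})\leq C\theta.$$
The contraction principle gives $w\in\mathcal K$, with $\|w\|\leq C\theta$ and depending continuously on $\mathbf s$, such that
\begin{equation}\label{LS}
L(\hat U+w)-f(\hat U+w)=\sum_\alpha\gamma_\alpha L\hat Z_\alpha
\end{equation}
for some numbers $\gamma_\alpha$. Let $b^j_\alpha(\mathbf s)$ be the integral over $B_R$ of \eqref{LS} against $\hat Z_\alpha$. The Gram matrix of the $\hat Z_\alpha$ is uniformly invertible. Hence the $\gamma_\alpha$ are $O(|b^j|)$, and they vanish when $b^j(\mathbf s)=0$.

\smallskip
3. \emph{We claim that $\theta_j^{-2}b^j(\mathbf s)-\cB(H^{s_j})\to0$ as $j\to\infty$, uniformly in $\mathbf s$.} It suffices to consider sequences along which $H^{s_j}$ converges. Dropping $\alpha$, we write
\begin{align*}
b^j={}&\int\hat Z(\Delta\hat U-f(\hat U))+\int w(\Delta-f'(\hat U))\hat Z+\int\hat Z(L-\Delta)\hat U\\
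&+\int w(L-\Delta)\hat Z-\int\hat Z\bigl(f(\hat U+w)-f(\hat U)-f'(\hat U)w\bigr).
\end{align*}
The first two terms are $O(R^{-2a}+\theta R^{-a})=o(\theta^2)$. Because $\int ZA_1U=0$, the third is
$$O(\theta R^{d'-2a})+\theta^2\int ZA_2U+o(\theta^2)=\theta^2\int ZA_2U+o(\theta^2).$$
In the fourth, $\theta^{-1}(L-\Delta)\hat Z\to A_1Z$ in $L^{2n/(n+2)}$. The last integrand is bounded by $CU^{p-1}w^2$, because $|\hat Z|\leq C\hat U$ and $p\leq2$.

It follows that $b^j$ and the $\gamma_\alpha$ are $O(\theta^2)$. We divide \eqref{LS} by $\theta$ and pass to the limit. This shows that $w/\theta$ converges to $v(H)$, weakly in $L^{2n/(n-2)}$ and strongly in $L^2_{loc}$. Since $U^{p-1}\in L^{n/2}$, we may pass to the limit in the last two terms. We get
$$\theta^{-2}b^j\longrightarrow\int Z\bigl(A_2U+A_1v-\tfrac12f''(U)v^2\bigr),$$
and the claim follows from Lemma \ref{deriv}.

\smallskip
4. \emph{Choice of the metric.} For $j_0$ large, the map
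$$\mathbf s\longmapsto\bigl(s_j-\theta_j^{-2}b^j(\mathbf s)\bigr)_{j\geq j_0}$$
is continuous from the compact convex set $\prod_j\mathbb B$ to itself. By the Schauder--Tychonoff theorem, it has a fixed point $\mathbf s$. For $g=g_{\mathbf s}$, the right-hand side of \eqref{LS} vanishes for every $j\geq j_0$.

Since $L>0$, the solution $\hat U+w$ is nonnegative. It is then smooth and positive, by Trudinger's regularity theorem and the maximum principle. Scaling back, we obtain $u_j\in\cM^G(g)$ with $\int_{B(x_j,\e_j)}u_j^{p+1}\geq C^{-1}$. So $\max u_j\to\infty$.
\end{proof}

\begin{lemma}\label{zero}
The map $\cB$ has a regular zero in each of the following cases:
\begin{enumerate}
\item $n\geq25$ and $\Gamma$ fixes a nonzero algebraic Weyl tensor $W$ on $\R^n$;
\item $n\geq32$ and $SO(n-1)\subset\Gamma\subset O(n-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We use the following result, from \cite[Section 4]{Br2} for $n\geq52$ and \cite[Section 4]{BM} for $25\leq n\leq51$. For any nonzero $W$, there is a polynomial $\pi$ of degree at most $3$ with the following property. If $\bar H_{ik}(x)=\pi(|x|^2)W_{ipkq}x_px_q$, then the function
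$$F(\xi,\e)=-E\bigl(\bar H(\xi+\e\,\cdot)\bigr)$$
has a critical point $(0,\e_*)$ with positive definite Hessian. Since $\bar H$ is divergence-free, this is the function denoted by $F$ in those papers, after the substitution $x=\xi+\e y$.

For $\xi\in\ff$, the tensor $\bar H(\xi+\e\,\cdot)$ is $\Gamma$-invariant, and its degree is at most $8<a$. Its image under $\cB$ is $-\frac\e2(\partial_\e F,\partial_\xi F|_\ff)$. The Hessian of $F$ is nondegenerate in the variables $(\xi,\e)\in\ff\times\R$. So $\bar H(\e_*\,\cdot)$ is a regular zero.

2. Here $\ff=\R e$. Let $\cA=\cA^+\oplus\cA^-$ be the space of $O(n-1)$-invariant elements of $\cS'$, split according to the parity of the degree. The two summands are $E$-orthogonal, because $E$ is invariant under $y\mapsto-y$. Put
$$\Theta(H,K)=E(H,\partial_eK)+E(\partial_eH,K).$$
This form vanishes when $H$ and $K$ have the same parity. For $H\in\cA^+$ we thus have $\cB(H)=(\cP(H),0)$. The differential of $\cB$ at $H$ is $(2\cP(H,K),0)$ in a direction $K\in\cA^+$, and $(0,\Theta(H,K))$ in a direction $K\in\cA^-$.

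Let $Y$ be the zonal harmonic of degree $2$, and let $H_4=e^{4t}Y^\circ\in\cA^+$. Then $\cP(H_4)=4E(H_4)>0$. By Theorems \ref{formula} and \ref{sign}, $\cP$ is negative at some $\psi(t)Y^\circ\in\cA^+$. So $\cP$ is indefinite on $\cA^+$, and its zeros with nonzero differential span $\cA^+$. Therefore one of them is a regular zero of $\cB$, unless $\Theta=0$ on $\cA$.

Suppose that $\Theta=0$, which means that $\partial_e$ is skew for $E$. Integrating $H_4$ five times in $y_1$, we find $K\in\cA$ of degree $9<a$ with $\partial_e^5K=H_4$. Then
$$E(H_4)=E(H_4,\partial_e^5K)=-E(\partial_e^5H_4,K)=0,$$
which is false.
\end{proof}

\section{Proof of the main theorem}\label{S6}

\begin{lemma}\label{alg}
Let $n\geq25$, and let $\Gamma\subset O(n-1)\subset O(n)$ be a closed subgroup which is trivial or of positive dimension. Then either $\Gamma$ contains $SO(n-1)$, or $\Gamma$ fixes a nonzero algebraic Weyl tensor on $\R^n$.
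\end{lemma}

\begin{proof}
If $\Gamma$ acts reducibly on $\R^{n-1}$, it preserves an orthogonal splitting of $\R^n$ into two subspaces of dimensions $n_1,n_2\geq2$. It then fixes the Weyl tensor of $S^{n_1}\times S^{n_2}$, which is not zero.

Suppose that $\Gamma$ is irreducible on $\R^{n-1}$, so that $\dim\Gamma>0$. Every invariant algebraic curvature tensor on $\R^{n-1}$ is Einstein. It suffices to find one whose sectional curvature is not constant. Its Weyl part, extended by zero to $\R^n$, is then the required tensor.

Let $\mathrm{pr}$ be the orthogonal projection of $\Lambda^2\R^{n-1}$ onto the Lie algebra $\mathfrak g$ of $\Gamma$. The function $|\mathrm{pr}(x\wedge y)|^2$ is the sectional curvature of an invariant curvature tensor. If it is not constant, we are done. If it is constant, it is positive, so $\mathfrak gx=x^\perp$ for all $x\neq0$. The identity component of $\Gamma$ is then transitive on $S^{n-2}$.

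We apply the classification of Montgomery, Samelson and Borel \cite[7.13]{Bes}. Since $n-1\geq24$, this component is one of
$$SO(n-1),\quad SU(k),\quad U(k),\quad Sp(k),\quad Sp(k)U(1),\quad Sp(k)Sp(1).$$
Except in the first case, $\Gamma$ normalizes $SU(k)$ or $Sp(k)$. Hence it normalizes the commutant of that group, which is $\mathbb C$ or $\mathbb H$. So $\Gamma$ fixes the curvature tensor of $\mathbb CP^k$ or of $\mathbb HP^k$.
\end{proof}

\begin{proof}[\textbf{Proof of the main theorem}]
If $n\leq24$, then $\cM^G(g)$ is a closed subset of the set of all solutions, which is compact by Theorem \ref{known}. If $n\geq25$ and (2) or (3) is satisfied, we apply Theorem \ref{compact}.

Suppose now that none of the three conditions is satisfied. We first choose the point $P$. If $G$ is finite, we take a point with trivial isotropy. Otherwise, the fixed point set of $G_0$ is infinite, so it has a component $F$ of positive dimension. Each element of the finite group $G/G_0$ fixes either all of $F$ or a nowhere dense subset of it. We take $P\in F$ outside these nowhere dense subsets. Its isotropy group then contains $G_0$ and fixes $T_PF$ pointwise.

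In both cases, the orbit of $P$ is finite. Its isotropy group $\Gamma$ acts faithfully on $T_PM$, has identity component $G_0$, and satisfies the hypothesis of Lemma \ref{alg}.

If $\Gamma$ fixes a nonzero Weyl tensor, Lemma \ref{zero}(1) applies, because $n\geq25$. If not, $\Gamma$ contains $SO(n-1)$, so that $G_0\cong SO(n-1)$. Since (3) fails, $n\geq32$, and Lemma \ref{zero}(2) applies. In either case $\cB$ has a regular zero. Theorem \ref{glue} then gives the last assertion of the main theorem, and in particular (C) fails.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
The finite orbits of a connected group are its fixed points. A torus action with isolated fixed points therefore satisfies (2). For $k\leq n-1$, the group $SO(k)$ fixes a great sphere of dimension $n-k\geq1$ in $S^n$, so (2) fails. It is isomorphic to $SO(n-1)$ only when $k=n-1$.
\end{proof}

\begin{thebibliography}{99}

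\bibitem{AHP} C.~Afeltra, P.~T.~Ho and A.~Pinamonti, \emph{Compactness in dimension five and equivariant noncompactness for the CR Yamabe problem}, arXiv:2603.12157.

\bibitem{Aub} T.~Aubin, \emph{Sur quelques probl\`emes de courbure scalaire}, J. Funct. Anal. \textbf{240} (2006), 269--289.

\bibitem{Bes} A.~L.~Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Br1} S.~Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. \textbf{170} (2007), 541--576.

\bibitem{Br2} S.~Brendle, \emph{Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc. \textbf{21} (2008), 951--979.

\bibitem{BM} S.~Brendle and F.~C.~Marques, \emph{Blow-up phenomena for the Yamabe equation II}, J. Differential Geom. \textbf{81} (2009), 225--250.

\bibitem{BW} S.~Brendle and Y.~Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

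\bibitem{CGS} L.~Caffarelli, B.~Gidas and J.~Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. \textbf{42} (1989), 271--297.

\bibitem{GKW} L.~Gong, S.~Kim and J.~Wei, \emph{Compactness and non-compactness theorems of the fourth- and sixth-order constant $Q$-curvature problems}, preprint, 2025.

\bibitem{GLM} L.~Gong, Y.~Y.~Li and A.~Matos, \emph{On the sharp vanishing order of the Weyl tensor at a blow-up point for the Yamabe equation in all dimensions}, arXiv:2611.33646.

\bibitem{HV} E.~Hebey and M.~Vaugon, \emph{Le probl\`eme de Yamabe \'equivariant}, Bull. Sci. Math. \textbf{117} (1993), 241--286.

\bibitem{Ho} P.~T.~Ho, \emph{Blow-up phenomena for the equivariant Yamabe equation}, as cited in \cite{AHP}.

\bibitem{KMS} M.~A.~Khuri, F.~C.~Marques and R.~M.~Schoen, \emph{A compactness theorem for the Yamabe problem}, J. Differential Geom. \textbf{81} (2009), 143--196.

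\bibitem{LP} J.~M.~Lee and T.~H.~Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. \textbf{17} (1987), 37--91.

\bibitem{LZ} Y.~Y.~Li and M.~Zhu, \emph{Yamabe type equations on three-dimensional Riemannian manifolds}, Commun. Contemp. Math. \textbf{1} (1999), 1--50.

\bibitem{Loh} J.~Lohkamp, \emph{The higher dimensional positive mass theorem I}, arXiv:math/0608795.

\bibitem{Mad1} F.~Madani, \emph{Equivariant Yamabe problem and Hebey--Vaugon conjecture}, J. Funct. Anal. \textbf{258} (2010), 241--254; arXiv:0903.3357.

\bibitem{Mad2} F.~Madani, \emph{Hebey--Vaugon conjecture II}, arXiv:1101.3689.

\bibitem{Mar} F.~C.~Marques, \emph{A priori estimates for the Yamabe problem in the non-locally conformally flat case}, J. Differential Geom. \textbf{71} (2005), 315--346.

\bibitem{SY} R.~Schoen and S.-T.~Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, arXiv:1704.05490.

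\end{thebibliography}

\end{document}
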